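\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{introthm}{Theorem \ref{thm:zeta}}
\newtheorem*{introex}{Example \ref{ex:full}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Cpt}{Cpt}
\DeclareMathOperator{\tr}{tr}

\title{Compactification of isomorphisms between\\ automorphism groups of shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
    We show that an abstract isomorphism between the automorphism groups of two mixing shifts of finite type descends to periodic boundary conditions of every sufficiently large circumference.
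    From this we deduce that the automorphism group, and even its commensurability class, determines the zeta function of the shift.
    In particular, the full shifts on two and on three symbols have non-isomorphic automorphism groups, which answers a question of Boyle, Lind and Rudolph.
\end{abstract}

\tableofcontents

\section{Introduction}
A shift of finite type $X$ is the configuration space of a one-dimensional lattice system with local constraints.
Its symmetries are the homeomorphisms that commute with the translation $\sigma$.
By the Curtis--Hedlund--Lyndon theorem \cite{Hed69}, each of them is given by a local rule.
The group $\Aut(X)$ is therefore the group of reversible cellular automata on $X$.

This group is large, and it is hard to see what it remembers about $X$.
For the full shift $X_n = \{1, \dots, n\}^\ZZ$, Kim and Roush \cite{KR90} embedded $\Aut(X_n)$ in the automorphism group of every infinite mixing shift of finite type, so full shifts cannot be told apart by the subgroups that occur.
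Ryan \cite{Rya72} proved that the center consists of the powers of $\sigma$.
This separates $\Aut(X_2)$ from $\Aut(X_4)$, since $\sigma$ has a square root in the second group and none in the first.
It says nothing about the following question, raised in 1988 by Boyle, Lind and Rudolph \cite{BLR88} and repeated in Boyle's problem list \cite{Boy08}.

\begin{question}\label{q:blr}
    Are $\Aut(X_2)$ and $\Aut(X_3)$ isomorphic?
    More generally, which invariants of a mixing shift of finite type are determined by its automorphism group?
\end{question}

The closest results we know concern a bigger object, the stabilized group of homeomorphisms that commute with some power of $\sigma$.
Hartman, Kra and Schmieding \cite{HKS22} distinguished some full shifts by this group, and Schmieding \cite{Sch22} showed that it determines the entropy up to a rational factor.
Epperlein and Schmieding \cite{ES24} showed that isomorphisms between stabilized groups of full shifts induce bijections of periodic points.
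An isomorphism of ordinary automorphism groups does not come with an extension to the stabilized groups, and to our knowledge Question \ref{q:blr} has remained open.

Our approach has a parallel in Ikeda's work on quantum spin chains \cite{Ike25}.
He wraps a locally presented chain around a circle of circumference $k$, and shows that a locality-preserving isomorphism descends to the circle once $k$ is large.
A single circle loses information.
The sequence of all circles, taken modulo finitely many terms, is faithful \cite[Corollary 4.5]{Ike25}, and comparing multiplicities for large $k$ gives obstructions \cite[Corollary 4.9]{Ike25}.
For a shift of finite type the wrapped system is the set of periodic points, on which the action of $\Aut(X)$ is classical \cite{BK87, BLR88}.
The difficulty is that an abstract isomorphism of groups has no locality to begin with.

\begin{question}\label{q:descend}
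    Does an abstract isomorphism $\Aut(X) \to \Aut(Y)$ descend to all but finitely many circles?
\end{question}

Our first result answers Question \ref{q:descend} affirmatively (Theorem \ref{thm:descend}).
For large $k$, the group $\Aut(X)$ maps onto the symmetric group of the periodic orbits of length $k$, and the task is to recognize these quotients algebraically.
We do not classify the finite quotients of $\Aut(X)$.
We show that every almost simple quotient either comes from periodic orbits or kills one fixed finite subgroup (Theorem \ref{thm:congruence}).
This is enough once finitely many circles may be discarded, because a fixed finite simple subgroup survives on all large circles of $Y$.

Our second result compares sizes and settles Question \ref{q:blr} for the zeta function.

\begin{introthm}
    Let $X$ and $Y$ be infinite mixing shifts of finite type.
    If $\Aut(X)$ and $\Aut(Y)$ are isomorphic, or merely have isomorphic subgroups of finite index, then $\zeta_X = \zeta_Y$.
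    That is, $X$ and $Y$ have the same number of periodic orbits of each length.
\end{introthm}

\begin{introex}
    For $m, n \ge 2$, the groups $\Aut(X_m)$ and $\Aut(X_n)$ are isomorphic if and only if $m = n$.
\end{introex}

The same conclusion holds for the commutator subgroups and for the inert subgroups.
We do not decide whether $\Aut(X)$ determines $X$ up to conjugacy and reversal of direction.

Several of our tools are old.
Automorphisms built from markers go back to \cite{Hed69, BLR88}.
Controlled gates come from reversible computation \cite{Tof80}, and Salo has used them extensively in groups of cellular automata \cite{Sal22, Sal23}.
Our general position argument follows the pattern of Krieger's embedding theorem \cite{Kri82}.

Section \ref{sec:prelim} recalls periodic orbits and marker codes.
In Section \ref{subsec:support} we attach to each finite quotient a finite set of periodic points, its \textit{support}.
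In Section \ref{subsec:congruence} we use the support to prove the congruence theorem.
Section \ref{subsec:descend} compactifies an abstract isomorphism, and Section \ref{subsec:zeta} derives the obstruction and gives examples.

\section{Preliminary definitions and standard facts}\label{sec:prelim}
We present a shift of finite type (SFT) as the set of bi-infinite edge paths in a finite directed graph, with $(\sigma x)_i = x_{i+1}$.
See \cite{LM95} for background.
A \underline{mixing SFT} is always assumed to be infinite, so its adjacency matrix $A$ is primitive with Perron eigenvalue $\lambda_X > 1$.
An automorphism $g$ has \underline{radius} $d$ if $(gx)_i$ is determined by $x_{[i-d, i+d]}$.
Every automorphism has a radius.

We write $\Alt(r)$ for the alternating group of degree $r$.
For $r \ge 5$ it is simple and perfect, and it acts trivially on every set with fewer than $r$ elements.

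\subsection{Periodic Boundary Conditions}
The locally constant functions on $X$ are generated by the indicator functions of edges at single sites, subject to commutativity and to relations between neighboring sites.
If we keep these generators and relations and identify sites modulo $k$, as in \cite{Ike25}, we get the functions on the fixed points of $\sigma^k$.
We only need the free orbits in this set.

\begin{definition}\label{def:cpt}
    Let $O_k(X)$ be the set of $\sigma$-orbits of length exactly $k$, and let $o_k(X) = \# O_k(X)$.
    The \underline{compactification} of circumference $k$ is the natural homomorphism
    \begin{align}
        \Cpt^k : \Aut(X) \to \Sym(O_k(X)).
    \end{align}
    The \underline{zeta function} is
    \begin{align}\label{eq:zeta}
        \zeta_X(t) = \prod_{k \ge 1} (1 - t^k)^{-o_k(X)} = \det(I - tA)^{-1}.
    \end{align}
\end{definition}

Formula \eqref{eq:zeta} holds for every SFT.
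If $X$ is mixing, Perron--Frobenius theory gives $o_k(X) \sim \lambda_X^k / k$, and shows that each word of $X$ occurs in an orbit of length $k$ for all large $k$.
We also use two published results.

\begin{theorem}[{\cite[Theorem 7.2]{BLR88}}]\label{thm:blr}
    Let $X$ be a mixing SFT.
    For all large $k$, any two orbits of length $k$ are exchanged by an automorphism that fixes the other orbits of length $k$.
    In particular, $\Cpt^k$ is surjective for all large $k$.
\end{theorem}

\begin{lemma}[{\cite{Kri82}, \cite[Lemma 10.1.8]{LM95}}]\label{lem:krieger}
    Let $S$ be a subshift and $L \ge 2$.
    There is a clopen set $M \subseteq S$ such that $M, \sigma M, \dots, \sigma^{L-1} M$ are pairwise disjoint, and the points whose orbits miss $M$ are exactly the points with a period less than $L$.
\end{lemma}

In \cite{LM95} the conclusion is that every window of length $2L+1$ in such a point has a period less than $L$.
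The form above follows, because consecutive windows have the same least period by the Fine--Wilf theorem.

The next lemma is the faithfulness property that we need.

\begin{lemma}\label{lem:faithful}
    Let $X$ be a mixing SFT and let $H \le \Aut(X)$ be a nontrivial perfect group.
    \begin{enumerate}
        \item If $H$ preserves a $\sigma$-orbit, then it fixes that orbit pointwise.
        \item $\Cpt^k(H) \ne 1$ for all large $k$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    An automorphism that preserves an orbit acts on it as a power of $\sigma$.
    So $H$ acts on the orbit through an abelian group, which proves (1).
    A nontrivial element of $H$ changes the coordinate $x_0$ for all $x$ in some nonempty cylinder.
    This cylinder meets an orbit of length $k$ for all large $k$, and by (1) $H$ does not preserve that orbit.
\end{proof}

\subsection{Marker Codes and Large Subgroups}
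To build automorphisms, we need words that can be exchanged without disturbing each other.

\begin{definition}
    A \underline{marker code} at a vertex $v$ is a set of loops at $v$, all of one length $\ell$, such that any two occurrences of these loops in a path either coincide or are disjoint.
\end{definition}

Replacing occurrences of code words by other code words neither creates nor destroys an occurrence.
Hence the permutations of a marker code act faithfully on the SFT by automorphisms.

\begin{lemma}\label{lem:code}
    Let $v$ be a vertex of an irreducible graph that is not a single cycle, and let $\alpha \ne \beta$ be first-return loops at $v$.
    For $N \ge 1$, the $2^N$ loops
    \begin{align}
        \mathcal{C}_N = \{ \alpha^3 \beta u \beta \mid u \in \{\alpha\beta, \beta\alpha\}^N \}
    \end{align}
    form a marker code.
    As words in $\alpha$ and $\beta$, they contain neither $\alpha^4$ nor $\beta^4$.
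\end{lemma}
\begin{proof}
    The loops $\alpha, \beta$ exist because the graph is not a cycle.
    All words of $\mathcal{C}_N$ have the same length, and the last claim is clear.
    Suppose a proper nonempty suffix of one code word is a prefix of another.
    It begins and ends at $v$, so it is a suffix and a prefix also as a word in the letters $\alpha, \beta$.
    It ends with $\beta$, so as a prefix it begins with $\alpha^3$.
    But $\alpha^3$ occurs in a code word only at the beginning.
\end{proof}

Our arguments use only big alternating subgroups, so we work in the following generality.

\begin{definition}\label{def:large}
    A subgroup $\Gamma \le \Aut(X)$ is \underline{large} if there is $r_0 \ge 5$ such that $\Gamma$ contains every subgroup of $\Aut(X)$ isomorphic to $\Alt(r)$ with $r \ge r_0$.
\end{definition}

Subgroups of finite index are large, since $\Alt(r)$ acts trivially on the cosets when $r$ exceeds the index.
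The commutator subgroup is large.
So is the kernel of any finite-dimensional linear representation, for instance the inert subgroup, which is the kernel of the dimension representation.

\begin{lemma}\label{lem:large}
    Let $X$ be a mixing SFT and let $\Gamma \le \Aut(X)$ be large.
    Then $\Cpt^k(\Gamma) \supseteq \Alt(O_k(X))$ for all large $k$.
\end{lemma}
\begin{proof}
    The copies of $\Alt(r)$ with $r \ge r_0$ generate a normal subgroup of $\Aut(X)$ that is contained in $\Gamma$.
    There is at least one such copy by Lemma \ref{lem:code}.
    By Theorem \ref{thm:blr} and Lemma \ref{lem:faithful}, the image of this subgroup is a nontrivial normal subgroup of $\Sym(O_k(X))$ for all large $k$.
\end{proof}

\section{Finite Quotients by Controlled Gates}\label{sec:quotients}
In this section $X$ is a mixing SFT and $\Gamma \le \Aut(X)$ is a large subgroup.
Fix an odd number $r \ge r_0$, and put
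\begin{align}
    R_1 = \ZZ / r\ZZ, \qquad R_2 = \ZZ/(r+2)\ZZ, \qquad R_3 = \ZZ / r\ZZ.
\end{align}
These groups have odd order, so their translations are even permutations.
Fix a marker code of length $\ell$ at a vertex $v$, consisting of \underline{cell words} $w(a_1, a_2, a_3)$ with $a_j \in R_j$ and two spare words $q_0, q_1$.
None of these choices depends on the quotients considered below.

\subsection{Controlled Gates and Their Supports}\label{subsec:support}
We treat each occurrence of a cell word as a memory with three registers.

\begin{definition}\label{def:gate}
    A \underline{cell} of $x \in X$ is a position $i$ at which a word $w(a_1, a_2, a_3)$ begins, and $a_j$ is the content of its \underline{$j$-th register}.
    Let $e_j : X \to X$ set the $j$-th register of every cell to $0$, and let
    \begin{align}
        Z_j = \{ x \in X \mid 0 \text{ is a cell of } x, \ e_j x = x \}.
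    \end{align}
    For a locally constant $f : Z_j \to \Alt(R_j)$, the \underline{gate} $\gamma_f$ on register $j$ applies the permutation $f(\sigma^i e_j x)$ to the $j$-th register of each cell $i$ of $x$.
\end{definition}

The maps $e_j$ are continuous, and they commute with $\sigma$ and with each other.
For $j \ne j'$, a point $x$ is determined by $e_j x$ and $e_{j'} x$.
Since $e_j \gamma_f = e_j$, the map $f \mapsto \gamma_f$ is a homomorphism into $\Aut(X)$.

For a nonempty clopen set $U \subseteq Z_j$, let $\mathcal{G}_U$ be the group of gates $\gamma_f$ with $f = 1$ outside $U$.
Let $H_U \le \mathcal{G}_U$ consist of those with $f$ constant on $U$.
Then $H_U \cong \Alt(R_j)$, and $\mathcal{G}_U$ is generated by the groups $H_V$ with $V \subseteq U$.
Thus $\mathcal{G}_U$ is perfect and lies in $\Gamma$.

Now let $\pi : \Gamma \to Q$ be a homomorphism to a finite group.
We first show that $\pi$ reads a control function at only finitely many points.

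\begin{definition}
    The \underline{support} of $\pi$ on register $j$ is
    \begin{align}
        F_j = \{ z \in Z_j \mid \pi(\mathcal{G}_U) \ne 1 \text{ for every clopen neighborhood } U \text{ of } z \}.
    \end{align}
\end{definition}

\begin{lemma}\label{lem:finite}
    The set $F_j$ is finite, and $\pi(\gamma_f)$ depends only on $f|_{F_j}$.
    If $U \cap F_j = \{z\}$, then $Q_z := \pi(H_U)$ is nontrivial and independent of $U$.
\end{lemma}
\begin{proof}
    Finitely many points of $F_j$ have disjoint clopen neighborhoods $U$.
    The corresponding groups $\pi(\mathcal{G}_U)$ are nontrivial, perfect and pairwise commuting, hence pairwise distinct.
    So $\# F_j$ is at most the number of subgroups of $Q$.

    If $f = 1$ on $F_j$, then the compact set $\{f \ne 1\}$ can be partitioned into finitely many clopen sets $U$ with $\pi(\mathcal{G}_U) = 1$.
    Hence $\pi(\gamma_f) = 1$, which proves the second claim.
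    If $U \cap F_j = \{z\}$, it follows that $\pi(H_U)$ does not depend on $U$ and equals $\pi(\mathcal{G}_U) \ne 1$.
\end{proof}

The support has many symmetries.
Call $h \in \Gamma$ \underline{$j$-neutral} if it commutes with $e_j$ and preserves the cells of every point together with the contents of their $j$-th registers.
Such an $h$ restricts to a homeomorphism of $Z_j$, and $h \gamma_f h^{-1} = \gamma_{f \circ h^{-1}}$.
Therefore
\begin{align}\label{eq:neutral}
    h F_j = F_j \qquad \text{for every $j$-neutral } h.
\end{align}
For example, a gate on a register $j' \ne j$ is $j$-neutral if its control function has the form $f \circ e_j$.

A finite set with this many symmetries must consist of periodic points.
This is how periodic boundary conditions enter.

\begin{lemma}\label{lem:periodic}
    Every point of $F_j$ is periodic.
\end{lemma}
\begin{proof}
    Let $z \in Z_j$ be a point that is not periodic.
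    By Lemma \ref{lem:finite} and \eqref{eq:neutral}, it suffices to show that $z$ has arbitrarily many images under $j$-neutral elements.
    \begin{enumerate}
        \item Suppose $z$ has infinitely many cells.
        Let $j', j''$ be the other two registers.
        The points $e_{j'} z$ and $e_{j''} z$ determine $z$, so they are not both periodic.
        Say $y = e_{j'} z$ is not periodic.
        As $i$ runs over the cells of $z$, the points $\sigma^i y \in Z_{j'}$ are distinct and are fixed by $e_j$.
        A control function of the form $f \circ e_j$ can take prescribed values at finitely many of them.
        So, given finitely many cells, there is a $j$-neutral gate on register $j'$ that changes $z$ at any chosen one of them and not at the others.

        \item Suppose $z$ has finitely many cells.
        Let $y = y_0 y_1 \cdots$ be the infinite path that follows the last cell word, and let $N \ge r$.
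        By the pigeonhole principle there are $s \ge 0$ and $b \ge N$ with
        \begin{align}
            y_{[s, s+\ell)} = y_{[s + b\ell, s + b\ell + \ell)} =: u.
        \end{align}
        Let $\mathcal{P}$ be the set of paths of length $s + b\ell + \ell$ that begin at $v$, end with $u$, and contain no cell word.
        It contains the initial segment of $y$ of this length.
        It also contains the $2^b$ paths $q_{\epsilon_1} \cdots q_{\epsilon_b} y_{[0, s+\ell)}$, since no cell word can overlap $q_0$ or $q_1$.

        Let $\tau \in \Alt(\mathcal{P})$ act on $x \in X$ as follows.
        Whenever a cell word is immediately followed by a path of $\mathcal{P}$ in which no cell of $x$ begins, replace that path by its image under $\tau$.
        These paths are disjoint from each other and from all cell words of $x$, and their last $\ell$ letters do not change.
        A new cell word would have to meet a changed letter.
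        It would then either overlap the preceding cell word or lie inside a path of $\mathcal{P}$, and both are impossible.
        So the cells are preserved, and we obtain a faithful action of $\Alt(\mathcal{P})$ by automorphisms.
        These lie in $\Gamma$ because $\# \mathcal{P} \ge 2^N \ge r_0$.
        They neither read nor write registers, so they are $j$-neutral.
        They move $z$ to at least $2^N$ different points. \qedhere
    \end{enumerate}
\end{proof}

Later we will use register $2$ as scratch space, and for this its content must not be needed to read off the phase of $z$.
The next lemma arranges that.

\begin{lemma}\label{lem:pair}
    Suppose $F_1 \ne \emptyset$.
    Then there are $z, z' \in F_1$ such that
    \begin{enumerate}
        \item $z$ and $e_2 z$ have the same least period $p$;
        \item $z'$ has period $p$ and the same cells as $z$, but does not lie in the $\sigma$-orbit of $z$.
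    \end{enumerate}
\end{lemma}
\begin{proof}
    Take any $z \in F_1$, and let $p_0$ be the least period of $y = e_3 z$.
    Let $f$ on $Z_3$ be translation by $1$ on a clopen set that meets the orbit of $y$ only in $y$, and the identity elsewhere.
    The gate $h = \gamma_{f \circ e_1}$ is $1$-neutral, so $hz \in F_1$.
    It adds $1$ to the third register of $z$ at the positions in $p_0 \ZZ$, and $e_3 hz = y$.

    We claim that $z$ or $hz$ satisfies (1).
    Otherwise $e_2 z$ has a period $s \notin p_0 \ZZ$, and $e_2 hz$ has a period $s' \notin p_0 \ZZ$.
    Let $\phi, \phi' : \ZZ \to \ZZ/r\ZZ$ record the third registers of $z$ and $hz$, with value $0$ away from the cells.
    They have periods $s$ and $s'$, so $\delta = \phi' - \phi$ satisfies
    \begin{align}
        \delta(0) - \delta(s) - \delta(s') + \delta(s + s') = 0.
    \end{align}
    But $\delta$ is the indicator function of $p_0 \ZZ$, so the left side is $1$ or $2$, which is nonzero in $\ZZ/r\ZZ$.
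    This proves the claim, and we rename the good point $z$.

    The group $H_{Z_3}$ is perfect and does not fix $z$.
    By Lemma \ref{lem:faithful}, one of its elements takes $z$ to a point $z'$ outside the orbit of $z$.
    This element is $1$-neutral, so $z' \in F_1$ and (2) holds.
\end{proof}

\subsection{Congruence Quotients}\label{subsec:congruence}
Assume $F_1 \ne \emptyset$, and fix $z, z', p$ as in Lemma \ref{lem:pair}.
Let $\rho > 0$ be the density of the cells of $z$.
Consider the disjoint subshifts
\begin{align}
    S = e_1^{-1} \{ \sigma^i z \mid i \in \ZZ \}, \qquad S' = e_1^{-1} \{ \sigma^i z' \mid i \in \ZZ \},
\end{align}
in which the first registers are free and everything else is periodic.
The map $e_2$ is injective on $S$.
Indeed, by Lemma \ref{lem:pair} (1), the point $e_1 e_2 x$ determines which shift of $z$ equals $e_1 x$.

An automorphism of huge radius can fix all points of small period and still make $S$ meet $S'$.
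The key step is that such an intersection can be removed by a gate that $\pi$ does not see.
The bound $n$ below does not depend on the automorphism.

\begin{lemma}\label{lem:position}
    There is $n \ge 1$ with the following property.
    If $g \in \Aut(X)$ fixes every point of least period at most $n$, then there is $h \in \ker \pi$ with $gh(S) \cap S' = \emptyset$.
\end{lemma}
\begin{proof}
    By Lemmas \ref{lem:finite} and \ref{lem:periodic}, we can choose $n$ so that every point of $F_2$ has least period at most $n$, and
    \begin{align}\label{eq:count}
        (r+2)^{\rho m} > p \, r^{\rho m} \qquad \text{for all } m > n.
    \end{align}
    Given $g$, let $W = g^{-1} S'$.
    Call $x'$ a \textit{variant} of $x$ if $e_2 x' = e_2 x$.
    We will move each point of $S$ to a variant outside $W$.
    \begin{enumerate}
        \item \textit{Long blocks.}
        The subshift $S'$ has $O(r^{\rho L})$ blocks of length $L$.
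        So does $W$, with a constant depending on the radius of $g^{-1}$.
        A block of $S$ of length $L$ contains $\rho L - O(1)$ complete cell words, and each second register has $r+2$ values.
        We can therefore fix $L > n$ such that every block $b$ of $S$ of length $L$ can be changed, in the second registers of its complete cell words, to a block $\hat{b}$ that does not occur in $W$.

        \item \textit{Short periods.}
        Let $E$ be the finite set of points of $S$ with a period less than $L$.
        Let $x \in E$ have least period $m$, which is a multiple of $p$.
        If $m \le n$, then $gx = x \notin S'$, so $x \notin W$, and we put $\hat{x} = x$.
        If $m > n$, then $x$ has $(r+2)^{\rho m}$ variants fixed by $\sigma^m$.
        The subshift $W$ is conjugate to $S'$, so it has at most $p \, r^{\rho m}$ points fixed by $\sigma^m$.
        By \eqref{eq:count} we can choose a variant $\hat{x} \notin W$ fixed by $\sigma^m$.
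        We make this choice once in each orbit and extend it so that $x \mapsto \hat{x}$ commutes with $\sigma$.

        \item \textit{Patching.}
        Let $M \subseteq S$ be given by Lemma \ref{lem:krieger}.
        Choose a locally constant $\kappa : S \to R_2$ such that, for $x \in E$ with a cell at $0$, the value $\kappa(x)$ is the second register of $\hat{x}$ at $0$.
        For $x \in S$, define $\psi(x)$ by making the following changes.
        For each $i$ with $\sigma^i x \in M$, replace the block $b = x_{[i, i+L)}$ by $\hat{b}$.
        These blocks are disjoint.
        For each cell $i$ whose word is disjoint from all these blocks, write $\kappa(\sigma^i x)$ in its second register.

        The map $\psi$ is continuous and commutes with $\sigma$, and $\psi(x)$ is a variant of $x$.
        If $x \in E$, then $\psi(x) = \hat{x}$.
        Otherwise $\psi(x)$ contains a block $\hat{b}$.
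        In both cases $\psi(x) \notin W$.

        \item \textit{The gate.}
        The map $e_2$ is a conjugacy from $S$ onto the closed set $e_2 S$.
        For $x \in S$ with a cell at $0$, let $f(e_2 x)$ be the translation of $R_2$ that takes the second register of $x$ at $0$ to that of $\psi(x)$.
        This is a locally constant function on $Z_2 \cap e_2 S$.
        If $e_2 x \in F_2$, then $x$ has least period at most $n$, so $\psi(x) = x$ and $f(e_2 x) = 1$.
        Hence $f$ extends to a locally constant function $Z_2 \to \Alt(R_2)$ that equals $1$ on $F_2$.
        The gate $h = \gamma_f$ agrees with $\psi$ on $S$, so $h(S) \cap W = \emptyset$.
        By Lemma \ref{lem:finite}, $\pi(h) = 1$. \qedhere
    \end{enumerate}
\end{proof}

Gates concentrated near disjoint subshifts commute.
Some care is needed, because the control windows grow as the gates are concentrated.

\begin{lemma}\label{lem:commute}
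    If $g \in \Gamma$ and $g(S) \cap S' = \emptyset$, then $\pi(g) Q_z \pi(g)^{-1}$ commutes with $Q_{z'}$.
\end{lemma}
\begin{proof}
    For $d \ge \ell$, let $U$ and $U'$ be the sets of points of $Z_1$ that agree on $[-d, d]$ with $z$ and with $z'$, respectively.
    For large $d$ we have $\pi(H_U) = Q_z$ and $\pi(H_{U'}) = Q_{z'}$.
    It thus suffices to show that, for large $d$, every $\chi \in g H_U g^{-1}$ commutes with every $\chi' \in H_{U'}$.
    Put
    \begin{align}
        P(x) = \{ i \mid \sigma^i e_1 g^{-1} x \in U \}, \qquad P'(x) = \{ i \mid \sigma^i e_1 x \in U' \}.
    \end{align}
    There is a constant $c$, depending on $\ell$ and the radii of $g^{\pm 1}$ but not on $d$, such that the following hold for $(\chi, P)$ and likewise for $(\chi', P')$.
    \begin{enumerate}
        \item $P(\chi x) = P(x)$, and $\chi x$ differs from $x$ only within distance $c$ of $P(x)$.
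        \item The block $x_{[i-d-c, i+d+c]}$ determines the letter $(\chi x)_i$ and whether $i \in P(x)$.
    \end{enumerate}

    We claim that for large $d$, and for every $x$, the sets $P(x)$ and $P'(x)$ are at distance more than $d + 3c$.
    If not, then for arbitrarily large $d$ we find $x$ with $i \in P(x)$, $i' \in P'(x)$ and $|i - i'| \le d + 3c$.
    Shift $x$ so that the origin lies midway between $i$ and $i'$.
    On a window of radius $d/2 - O(1)$ about the origin, $e_1 g^{-1} x$ agrees with a shift of $z$, and $e_1 x$ agrees with a shift of $z'$.
    A limit of such points lies in $g(S) \cap S'$, a contradiction.

    Fix such a $d$.
    Then $\chi'$ does not change $x$ within distance $d + 2c$ of $P(x)$, so $P(x) \subseteq P(\chi' x)$.
    The same holds for $\chi'^{-1}$, so $P(\chi' x) = P(x)$.
    Likewise $P'(\chi x) = P'(x)$.
    It follows that both $\chi \chi' x$ and $\chi' \chi x$ agree with $\chi x$ within distance $c$ of $P(x)$, with $\chi' x$ within distance $c$ of $P'(x)$, and with $x$ elsewhere.
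\end{proof}

We can now recognize the compactifications among the finite quotients.
Recall that a finite group $Q$ is \underline{almost simple} if it has a nonabelian simple normal subgroup $Q_0$ with trivial centralizer.
Every nontrivial normal subgroup of $Q$ then contains $Q_0$.

\begin{theorem}\label{thm:congruence}
    Let $X$ be a mixing SFT and let $\Gamma \le \Aut(X)$ be large.
    There is a finite nonabelian simple subgroup $H \le \Gamma$ with the following property.
    If $\pi : \Gamma \to Q$ is a surjection onto an almost simple finite group and $\pi(H) \ne 1$, then $\pi$ factors through $\Cpt^k|_\Gamma$ for some $k$.
\end{theorem}
\begin{proof}
    Take $H = H_{Z_1}$.
    Since $\pi(H) \ne 1$, Lemma \ref{lem:finite} shows that $F_1 \ne \emptyset$.
    Let $z, z'$ and $n$ be as in Lemmas \ref{lem:pair} and \ref{lem:position}.
    Let $K$ be the normal subgroup of $\Gamma$ that fixes every point of least period at most $n$.

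    Let $g \in K$, and choose $h \in \ker \pi$ by Lemma \ref{lem:position}.
    Applying Lemma \ref{lem:commute} to $gh$, we see that $\pi(g) Q_z \pi(g)^{-1}$ commutes with $Q_{z'}$.

    Suppose $\pi(K) \ne 1$.
    Then $\pi(K) \supseteq Q_0$, so $Q_{z'}$ commutes with all $Q_0$-conjugates of $Q_z$, and hence with $[Q_0, Q_z]$.
    This is a normal subgroup of $Q_0$.
    It is nontrivial because $Q_z \ne 1$ and $Q_0$ has trivial centralizer, so it equals $Q_0$.
    Thus $Q_{z'} = 1$, contrary to Lemma \ref{lem:finite}.
    We conclude that $\pi(K) = 1$.

    Let $N_k = \Gamma \cap \ker \Cpt^k$, and suppose $\pi(N_k) \supseteq Q_0$ for all $k \le n$.
    For normal subgroups $N, N'$ we have $[N, N'] \subseteq N \cap N'$, and $Q_0$ is perfect.
    By induction, $\pi(N_1 \cap \dots \cap N_n) \supseteq Q_0$.
    But $(N_1 \cap \dots \cap N_n)/K$ is abelian, since it acts by rotations on each orbit of length at most $n$.
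    This contradicts $\pi(K) = 1$.
    Therefore $\pi(N_k) = 1$ for some $k \le n$.
\end{proof}

\section{Isomorphisms of Automorphism Groups}\label{sec:iso}
We apply Theorem \ref{thm:congruence} to the compactifications of a second shift.
This recovers the periodic orbits of large length.
A separate argument then recovers the number of short orbits.

\subsection{Compactification of an Abstract Isomorphism}\label{subsec:descend}
The following theorem answers Question \ref{q:descend}.
No continuity or locality is assumed for $\Psi$.

\begin{theorem}\label{thm:descend}
    Let $X, Y$ be mixing SFTs, and let $\Psi : \Gamma_X \to \Gamma_Y$ be an isomorphism between large subgroups of $\Aut(X)$ and $\Aut(Y)$.
    Then there are $k_0$ and bijections $\Psi_k : O_k(X) \to O_k(Y)$ for $k \ge k_0$ such that
    \begin{align}
        \Cpt^k(\Psi(g)) = \Psi_k \circ \Cpt^k(g) \circ \Psi_k^{-1} \qquad \text{for all } g \in \Gamma_X.
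    \end{align}
\end{theorem}
\begin{proof}
    Let $H \le \Gamma_X$ be given by Theorem \ref{thm:congruence}, and let $m$ be large.
    By Lemma \ref{lem:large}, the image of $\Cpt^m \circ \Psi$ is the alternating or the symmetric group of $O_m(Y)$, which is almost simple.
    By Lemma \ref{lem:faithful}, $\Cpt^m(\Psi(H)) \ne 1$.
    Hence, for some $k = k(m)$, the map $\Psi$ induces a surjection
    \begin{align}\label{eq:surj}
        \Cpt^{k}(\Gamma_X) \to \Cpt^m(\Gamma_Y).
    \end{align}
    The order of the right side tends to infinity with $m$, so $k(m) \to \infty$.
    For large $m$, the left side is therefore an alternating or symmetric group of degree at least $7$.
    Its proper quotients have order at most $2$, so \eqref{eq:surj} is an isomorphism.
    An isomorphism between such groups is induced by a bijection of the underlying sets.
    In particular, $o_{k(m)}(X) = o_m(Y)$.

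    It remains to show that $k(m) = m$.
    Applying the same argument to $\Psi^{-1}$, we see that the sets $\{o_k(X)\}$ and $\{o_m(Y)\}$ differ in finitely many elements.
    Both sequences are eventually strictly increasing, since $o_k(X) \sim \lambda_X^k/k$ and $o_m(Y) \sim \lambda_Y^m/m$.
    So there is an integer $c$ with $k(m) = m + c$ for all large $m$.
    Then $\lambda_X^{m+c} \sim \lambda_Y^m$, which forces $\lambda_X = \lambda_Y$ and $c = 0$.
\end{proof}

\subsection{Obstruction to Isomorphism from the Zeta Function}\label{subsec:zeta}
Theorem \ref{thm:descend} already shows that $X$ and $Y$ have the same entropy.
It determines $\zeta_X / \zeta_Y$ only up to finitely many factors $(1 - t^k)^{\pm 1}$.
To remove them, we pass to fixed subshifts whose zeta functions have no pole at a prescribed point.
The determinant formula in the proof is the inclusion--exclusion of Goulden and Jackson \cite{GJ79}; compare \cite{Lin89}.

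\begin{lemma}\label{lem:nopole}
    Let $X$ be a mixing SFT, $r \ge 5$ and $\omega \in \CC \setminus \{0\}$.
    There are finitely many subgroups $H_1, \dots, H_s \le \Aut(X)$, each isomorphic to $\Alt(r)$, whose common fixed set $S$ is an SFT such that $\zeta_S$ has no pole at $\omega$.
\end{lemma}
\begin{proof}
    Let $S \subseteq X$ be an irreducible SFT of positive entropy such that $\zeta_S$ has a pole at $\omega$.
    We will find $H \cong \Alt(r)$ whose fixed set $S_1$ in $S$ is again an irreducible SFT of positive entropy, with a pole of smaller order at $\omega$ or with none.
    The lemma then follows by induction, starting from $S = X$.

    After passing to a higher block presentation of $X$, we may assume that $S$ is given by an irreducible subgraph with adjacency matrix $B$.
    Let $G(t) = (I - tB)^{-1}$.
    If $\mu_i$ are the eigenvalues of $B$, then $\tr G(t) = \sum_i (1 - t\mu_i)^{-1}$ has a pole at $\omega$.
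    So some diagonal entry $G_{vv}(t)$ has a pole at $\omega$.
    Apply Lemma \ref{lem:code} to the subgraph and the vertex $v$, and keep $r$ of the code words.
    Call their length $\ell$.
    Let $H \le \Aut(X)$ be the alternating group of these $r$ words.
    Then $S_1$ consists of the points of $S$ that contain none of them.
    \begin{enumerate}
        \item \textit{The zeta function of $S_1$.}
        By inclusion--exclusion, the number of points of $S_1$ fixed by $\sigma^k$ is a signed count of the points of $S$ fixed by $\sigma^k$ with a $k$-periodic set of marked code words.
        Each marked word in a period contributes a factor $-1$.
        Code words do not overlap, so this is a weighted count of periodic paths in the subgraph with $r$ extra loops at $v$, each of length $\ell$ and weight $-1$.
        Writing $E_{vv}$ for the matrix unit at $v$, we obtain
        \begin{align}
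            \zeta_{S_1}(t)^{-1} = \det(I - tB + r t^\ell E_{vv}) = \zeta_S(t)^{-1} \left( 1 + r t^\ell G_{vv}(t) \right).
        \end{align}
        The last factor has a pole at $\omega$.
        So the polynomial $\zeta_{S_1}^{-1}$ vanishes at $\omega$ to smaller order than $\zeta_S^{-1}$.

        \item \textit{Irreducibility of $S_1$.}
        Every word of $S_1$ extends to a loop at $v$ that contains no code word.
        To extend it to the right, follow a point of $S_1$ that contains it until the next visit to $v$.
        If there is no such visit, follow the point for more than $\ell$ steps and then take a shortest path to $v$.
        The left side is similar.

        Two such loops can be joined by $\alpha^4 \beta^4$ without creating a code word.
        Indeed, a code word begins with $\alpha^3 \beta$, ends with $\beta$, and contains neither $\alpha^4$ nor $\beta^4$.
        Hence $S_1$ is irreducible.
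        It contains all concatenations of $\alpha^4 \beta^4$ and $\alpha^5 \beta^4$, so it has positive entropy. \qedhere
    \end{enumerate}
\end{proof}

\begin{theorem}\label{thm:zeta}
    Let $X$ and $Y$ be mixing SFTs.
    If a large subgroup of $\Aut(X)$ is isomorphic to a large subgroup of $\Aut(Y)$, then $\zeta_X = \zeta_Y$.
    In particular, this holds if $\Aut(X)$ and $\Aut(Y)$ have isomorphic subgroups of finite index.
\end{theorem}
\begin{proof}
    Let $\Psi : \Gamma_X \to \Gamma_Y$ be the isomorphism, and take $k_0$ and $\Psi_k$ from Theorem \ref{thm:descend}.
    By \eqref{eq:zeta},
    \begin{align}
        C(t) := \frac{\zeta_X(t)}{\zeta_Y(t)} = \prod_{k < k_0} (1 - t^k)^{o_k(Y) - o_k(X)}.
    \end{align}
    Choose $r \ge 5$ so large that $\Gamma_X$ contains all copies of $\Alt(r)$ in $\Aut(X)$, and so that each of $X$ and $Y$ has fewer than $r$ points of least period less than $k_0$.
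    Fix $\omega \ne 0$, and take $H_1, \dots, H_s$ and $S$ from Lemma \ref{lem:nopole}.
    Let $T \subseteq Y$ be the common fixed set of the groups $\Psi(H_i)$.
    It is an SFT, because it is the fixed set of finitely many local rules.

    For $k < k_0$, the groups $H_i$ and $\Psi(H_i)$ fix all points of least period $k$, by the choice of $r$.
    So $o_k(S) = o_k(X)$ and $o_k(T) = o_k(Y)$.
    For $k \ge k_0$, Lemma \ref{lem:faithful} shows that an orbit lies in $S$ exactly when each $H_i$ preserves it, and similarly for $T$.
    So $\Psi_k$ maps $O_k(S)$ onto $O_k(T)$.
    Therefore
    \begin{align}
        C(t) = \zeta_S(t) \cdot \zeta_T(t)^{-1}.
    \end{align}
    The first factor has no pole at $\omega$ and the second is a polynomial.
    As $\omega$ was arbitrary, $C$ has no poles in $\CC$.
    Exchanging $X$ and $Y$ shows that it has no zeros either.
    Since $C(0) = 1$, we get $C = 1$.
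\end{proof}

We end with some cases of the obstruction.
The first one answers the question of Boyle, Lind and Rudolph.

\begin{example}\label{ex:full}
    Let $m, n \ge 2$ with $m \ne n$.
    Then $\Aut(X_m)$ and $\Aut(X_n)$ are not isomorphic, and they have no isomorphic subgroups of finite index.
    Their commutator subgroups are not isomorphic, and neither are their inert subgroups.
\end{example}
\begin{proof}
    All these subgroups are large, and $\zeta_{X_n}(t) = (1 - nt)^{-1}$.
\end{proof}

A shift and its powers have the same stabilized automorphism group, but the ordinary groups separate them.

\begin{example}
    Let $X$ be a mixing SFT.
    The automorphism groups of the systems $(X, \sigma^a)$, $a \ge 1$, are pairwise non-isomorphic, even after passing to subgroups of finite index.
\end{example}
\begin{proof}
    The system $(X, \sigma^a)$ is a mixing SFT with Perron eigenvalue $\lambda_X^a$.
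\end{proof}

Finally, the group can distinguish two shifts that differ only in their shortest orbits.

\begin{example}
    Let $Y$ be the SFT with adjacency matrix $\left( \begin{smallmatrix} 0 & 1 \\ 2 & 1 \end{smallmatrix} \right)$.
    Then $o_k(Y) = o_k(X_2)$ for all $k \ge 3$, but $\Aut(Y)$ and $\Aut(X_2)$ have no isomorphic subgroups of finite index.
\end{example}
\begin{proof}
    The matrix is primitive with eigenvalues $2$ and $-1$.
    So $\zeta_Y(t) / \zeta_{X_2}(t) = (1 - t)/(1 - t^2)$, and both claims follow from \eqref{eq:zeta} and Theorem \ref{thm:zeta}.
\end{proof}

\end{document}
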